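\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\Att}{\mathcal A}
\newcommand{\Crit}{\mathcal C}
\newcommand{\diam}{\operatorname{diam}}

\title[Attracting skew products]{Attracting skew products have no wandering Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a skew product with polynomial or rational fiber maps of constant degree has no wandering Fatou components in the basin of an attracting invariant fiber. Nothing is assumed about the multiplier, or about the number or the orbits of the critical points. More precisely, the fibers containing a Fatou disk that does not pass into a bulging component form a set of Hausdorff dimension less than two. The main tool is a lower bound for the size of iterated continua, valid for every rational map. We also show that a polynomial endomorphism of $\C^2$ that extends to $\mathbb P^2$ has no wandering Fatou components with unbounded orbits.
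\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By Sullivan's theorem \cite{Sullivan}, a rational function of one variable has no wandering Fatou components. In two variables such components do occur. Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} found them for polynomial skew products
$$
F(z,w)=\bigl(f(z,w),g(w)\bigr),
$$
over the basin of a parabolic fixed point of $g$. Whether they can occur over the basin of an attracting fixed point has remained open, see \cite[Section 3]{Dujardin} and \cite{JS}. We show that they cannot.

Let $\mathcal B\subset\C$ be open, and let $g\colon\mathcal B\to\mathcal B$ be a holomorphic map, nowhere locally constant, whose orbits all converge to an attracting fixed point $0$. Let $f\colon\Ch\times\mathcal B\to\Ch$ be holomorphic, with fiber maps $f_w=f(\cdot,w)$ of degree $d\ge2$. We call $F$ an \emph{attracting skew product} and write $p=f_0$. This includes the setting of Peters and Smit \cite{PS}, where $f$ is a monic polynomial in $z$ and $\mathcal B$ is an attracting basin of a polynomial $g$. A Fatou component of $F$ is \emph{bulging} if it meets the invariant fiber $\{w=0\}$.

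\begin{thm}\label{thm:main}
Every Fatou component of an attracting skew product is eventually mapped into a bulging component, and every bulging component is preperiodic. In particular there are no wandering Fatou components.
\end{thm}

The earlier results concern polynomial fiber maps. Lilov \cite{Lilov} settled the case $g'(0)=0$, and Ji \cite{Ji1} the case where $|g'(0)|$ is small enough, depending on $f$. These two papers also show that the Fatou components of $p$ lie in the Fatou set of $F$. For an arbitrary multiplier, Peters and Smit \cite{PS} proved the theorem when $p$ is subhyperbolic, and Ji \cite{Ji2} under non-uniform hyperbolicity conditions on $p$. The closest result is that of Ji and Shen \cite{JS}. They proved the theorem for the unicritical maps $f(z,w)=z^d+c(w)$, and for several critical points under additional assumptions.

\medskip

As in \cite{PS}, the theorem follows from a statement about single fibers. A \emph{Fatou disk} is a disk in a fiber on which the iterates of $F$ form a normal family. We call a point \emph{stray} if it lies in a Fatou disk but none of its iterates lies in a bulging component. Peters and Vivas \cite{PV} showed that stray points can exist, so some fibers have to be excluded.

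\begin{prop}\label{prop:main}
Let $E\subset\mathcal B$ be the set of those $w$ whose fiber contains a stray point. Then $0\notin E$, and the Hausdorff dimension of $E$ is less than $2$. If $g'(0)=0$, then $E$ is empty.
\end{prop}

For polynomial fiber maps a disk without escaping points is a Fatou disk. Hence the orbit of every disk in a fiber over $w\notin E$ meets a bulging component. In \cite{PS} this was proved for almost every $w$, with $p$ subhyperbolic.

Part of our argument does not need an invariant fibration. It applies to the following case of a problem raised by Dujardin \cite[Section 3]{Dujardin}.

\begin{thm}\label{thm:infinity}
Let $G$ be a polynomial map of $\C^2$ of degree $d\ge2$ that extends holomorphically to $\mathbb P^2$. Then every Fatou component that contains a point with unbounded orbit is preperiodic.
\end{thm}

\begin{corollary}\label{cor:global}
Let $F$ be a polynomial skew product of degree at least $2$ that extends holomorphically to $\mathbb P^2$. Then every wandering Fatou component of $F$ eventually lies over a parabolic basin or a Siegel disk of $g$.
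\end{corollary}

Wandering components over Siegel disks are ruled out in a recent preprint of Ye \cite{Ye}. Together with that work, the corollary leaves only the parabolic basins, where the examples of \cite{ABDPR} live. We do not treat polynomial skew products whose degree in $z$ drops on the invariant fiber. For those even the basin of infinity of $p$ can fail to bulge \cite{Potthink}.

\medskip

The proof of Proposition \ref{prop:main} has three steps. First we show that, away from the attracting cycles, a rational map cannot shrink a continuum of subexponential size to exponentially small size. It follows that disks around stray points shrink exponentially fast. Next we show that this forces, infinitely often, a ball around a critical point to be strongly contracted and then to return close to a critical point. Finally we show that such returns occur in very few fibers. If the critical orbit depends strongly on $w$, it misses the critical points for most $w$. If it depends weakly on $w$, the contraction propagates to the invariant fiber, which contradicts the first step. Because of this dichotomy no transversality of the critical orbits is needed.

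Several ideas come from earlier work. Excluding fibers according to their critical orbits is the approach of \cite{PS} and \cite{JS}. Comparing the size of a disk with its distance to the invariant fiber goes back to \cite{Lilov} and \cite{Ji1}. The first step adapts the telescoping arguments of Levin, Przytycki and Shen \cite{LPS}, and uses a lemma of Przytycki \cite{Prz}.

\medskip

Section \ref{sec:outline} states the intermediate results and deduces Theorem \ref{thm:main} from them. The first step is carried out in Sections \ref{sec:continua} and \ref{sec:disks}. Section \ref{sec:super} treats the super-attracting case, where the argument is shorter, and contains the proof of Theorem \ref{thm:infinity}. The other two steps occupy Sections \ref{sec:small} to \ref{sec:area}.

\section{Outline and background}\label{sec:outline}

We use the spherical distance $\sigma$ with length element $|dz|/(1+|z|^2)$. We write $B(x,r)$ for closed spherical balls and $\D_r$ for open Euclidean disks centered at $0$, with $\D=\D_1$. The \emph{chart at $x$} is a coordinate obtained by rotating $x$ to the origin. On the unit disk of such a chart, $\sigma$ lies between half the Euclidean distance and the Euclidean distance. The \emph{radius} of a compact set $X$ about $x\in X$ is $\max_{y\in X}\sigma(x,y)$. The letter $C$ denotes constants that may change from line to line.

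Let $\Crit$ be the set of critical points of $p$, and $\Att$ the finite, possibly empty, set of its attracting periodic points. Fix a small $\eta_0>0$ such that the closed $3\eta_0$-neighborhood of $\Att$ lies in the attracting basins of $p$.

Iterates of stray points are stray, and preimages under $g$ do not increase Hausdorff dimension. It therefore suffices to work near the invariant fiber. After rescaling $w$ we may assume that, for $|w|,|w'|\le1$,
\begin{itemize}
\item $f_w$ is $L$-Lipschitz for a fixed $L\ge3$, and $\sigma(f_w,f_{w'})\le|w-w'|$;
\item if $\sigma(z,\Att)\le3\eta_0$, then $(z,w)$ converges to an attracting cycle of $F$.
\end{itemize}
So the orbit of a stray point over $\D$ keeps a distance of more than $3\eta_0$ from $\Att$.

Except in Section \ref{sec:super} we assume that $g'(0)\ne0$, and linearize:
$$
g(w)=\lambda w,\qquad |\lambda|=e^{-2a},\quad a>0.
$$
A base change $w\mapsto w^q$ lifts stray points to stray points and preserves dimensions. After such a change and a further rescaling, the critical points of $f_w$ are given by $2d-2$ holomorphic \emph{critical branches} $c(w)$, with $\sigma(c(w),c(w'))\le|w-w'|$.

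\medskip

A \emph{chain} is a sequence of continua $X_j\subset\Ch$ with base points $x_j\in X_j$ such that $\sigma(x_j,\Att)\ge\eta_0$. We write $r_j$ for the radius of $X_j$ about $x_j$, and $b_j=\log(1/r_j)$. The \emph{$j$-th error} of the chain is the larger of $\sigma(p(x_j),x_{j+1})$ and the Hausdorff distance between $p(X_j)$ and $X_{j+1}$. The next two statements hold for every rational map $p$ of degree at least $2$.

\begin{prop}\label{prop:continua}
For every $\epsilon>0$ there is $\gamma=\gamma(\epsilon)\in(0,1)$ with the following property. Let $N\ge1/\gamma$, and let $X_0,\dots,X_n$ be a chain with $n\le N$ whose $j$-th error is at most $\gamma r_{j+1}$. If $r_0\ge e^{-\gamma N}$, then $r_n\ge e^{-\epsilon N}$.
\end{prop}

\begin{corollary}\label{cor:continua}
For every $\epsilon>0$ there is $\gamma'=\gamma'(\epsilon)\in(0,1)$ with the following property. Let $m\ge1/\gamma'$, and let $X_m,\dots,X_n$ be a chain whose $j$-th error is at most $e^{-aj}$. If $r_m\ge e^{-\gamma'm}$, then $r_n\ge e^{-\epsilon n}$.
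\end{corollary}

Both remain true if $\gamma$ or $\gamma'$ is decreased. We fix
$$
\gamma_0=\gamma'(a),\qquad
\gamma_1=\min\{\gamma'(\gamma_0/4),\ \gamma_0/20,\ a\},\qquad
K_0=1/\gamma(\gamma_0/1000).
$$

\begin{prop}\label{prop:shrink}
Let $(z,w)$ be a stray point with $w\in\D$. Then $w\neq0$, and the $j$-th image of any sufficiently small disk around $z$ in the fiber has radius at most $e^{-\gamma_0j}$, for all large $j$.
\end{prop}

We now define the fibers that will be excluded. Let $m<n$ and $u$ be positive integers and let $c$ be a critical branch. For $w\in\D$ put
$$
W_m=B\bigl(c(\lambda^mw),e^{-u}\bigr),\qquad W_{j+1}=f_{\lambda^jw}(W_j).
$$
Let $Y(m,n,c,u)$ be the set of $w\in\D$ for which
\begin{enumerate}[(R1)]
\item $\diam W_j\le e^{-\gamma_1m/2}$ and $\sigma(W_j,\Att)\ge2\eta_0$, for $m\le j\le n$;
\item $\diam W_n\le\min\{e^{-K_0u},e^{-\gamma_0n/100}\}$;
\item every point of $W_n$ is within distance $e^{-\gamma_1m/2}$ of $\Crit$.
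\end{enumerate}

\begin{prop}\label{prop:returns}
There is a constant $K$ with the following property. If $w\in E\cap\D$, then for infinitely many $m$ the disk of radius $e^{-Km}$ around $w$ is contained in a set $Y(m,n,c,u)$ with $n,u\le Km$.
\end{prop}

\begin{prop}\label{prop:area}
For every $K$ there is $\kappa>0$ such that, for large $m$ and $n\le Km$, each set $Y(m,n,c,u)$ has area at most $e^{-\kappa m}$.
\end{prop}

These statements imply the main results.

\begin{proof}[Proof of Proposition \ref{prop:main}]
The case $g'(0)=0$ is treated in Section \ref{sec:super}. Otherwise $0\notin E$ by Proposition \ref{prop:shrink}. Let $E_m$ be the set of $w$ for which the disk of radius $e^{-Km}$ around $w$ lies in some $Y(m,n,c,u)$ with $n,u\le Km$. There are $O(m^2)$ such sets, and their union has area at most $e^{-\kappa m/2}$ for large $m$. Taking a maximal $2e^{-Km}$-separated subset, we cover $E_m$ by at most $e^{(2K-\kappa/2)m}$ disks of radius $2e^{-Km}$. Every point of $E\cap\D$ lies in infinitely many $E_m$. Hence the dimension of $E$ is at most $2-\kappa/(2K)$.
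\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The projection of a Fatou component to $\mathcal B$ is open, so the component contains a point over $\mathcal B\setminus E$. This point is not stray, so the component is eventually mapped into a bulging one.

Since $0\notin E$, every Fatou component of $p$ lies in the Fatou set of $F$. If $(z,0)$ belongs to a bulging component $\Omega$, then $z$ is in the Fatou set of $p$. By Sullivan's theorem two iterates of $z$ lie in the same Fatou component of $p$. The corresponding iterates of $\Omega$ lie in the same Fatou component of $F$.
\end{proof}

\section{Images of continua}\label{sec:continua}

All contradictions in this section come from one observation. Suppose that $r<\eta_0/2$ and that $B(y,r)$ contains a point at distance at least $\eta_0$ from $\Att$. Then
\begin{equation}\label{eq:trap}
p^q\bigl(B(y,r)\bigr)\not\subset B(y,r/2)\qquad\text{for all }q\ge1,
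\end{equation}
since otherwise the ball would contain an attracting periodic point. The next lemma is a version of \cite[Lemma 1]{Prz}.

\begin{lemma}\label{lem:sparse}
There is $c_0>0$ such that the following holds for all small $\rho>0$. Let $c\in\Crit\setminus\Att$, and let $x_0,\dots,x_q$, $q\ge1$, satisfy $\sigma(p(x_j),x_{j+1})\le\rho$. If $x_0,x_q\in B(c,\rho)$, then $q\ge c_0\log(1/\rho)$.
\end{lemma}

\begin{proof}
As $c$ is critical, $p$ maps $B(c,\sqrt\rho)$ into $B(x_1,C\rho)$. So $p^q$ maps it into $B(c,CL^q\rho)$. For small $\rho$ the ball $B(c,\sqrt\rho)$ contains no attracting periodic point, and therefore $CL^q\rho>\sqrt\rho/2$.
\end{proof}

\begin{lemma}\label{lem:dist}
There is a constant $C_1$ with the following property. Let $f=f_w$ with $|w|\le1$, let $X$ be a continuum of radius $r>0$ about $x\in X$, and let $r'$ be the radius of $f(X)$ about $f(x)$. Let $\delta$ be the distance from $x$ to the critical set of $f$, and put $\hat\delta=\max(r,\delta)$. Then $r\hat\delta^{d-1}/C_1\le r'\le Lr$, and for every $s\ge r$ we have $f(B(x,s))\subset B(f(x),s')$, where
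$$
\frac{s'}{r'}=\frac sr\Bigl(1+C_1\frac{s}{\hat\delta}\Bigr)^{d-1}.
$$
\end{lemma}

\begin{proof}
Let $a_1=x,a_2,\dots,a_d$ be the preimages of $f(x)$, and let $c_i$ be the critical points of $f$, both with multiplicity. Writing $f$ in homogeneous coordinates and using compactness, we have uniformly
$$
\sigma(f(y),f(x))\asymp\prod\sigma(y,a_i),\qquad \|f'(y)\|\asymp\prod\sigma(y,c_i).
$$
Put $\omega(s)=\prod\max(s,\sigma(x,a_i))$. Then $f(B(x,s))\subset B(f(x),C\omega(s))$. The function $\sigma(x,\cdot)$ takes every value in $[0,r]$ on $X$, so some $y\in X$ has distance at least $r/(4d)$ from all $a_i$. For this point $\sigma(y,a_i)\asymp\max(r,\sigma(x,a_i))$. Hence $r'\asymp\omega(r)$.

On $B(x,\delta/2)$ we have $\|f'\|\asymp\|f'(x)\|$. By Cauchy's estimates, for $\sigma(x,y)\le\delta/C$,
$$
\sigma(f(y),f(x))=\|f'(x)\|\,\sigma(y,x)\bigl(1+O(\sigma(y,x)/\delta)\bigr).
$$
This proves the inclusion for $s\le\delta/C$, and shows that $\sigma(x,a_i)\ge\delta/C$ for $i\ge2$. It follows that $\omega(r)\ge r(\hat\delta/C)^{d-1}$, and that $\omega(s)/\omega(r)\le(s/r)(Cs/\hat\delta)^{d-1}$ when $s\ge\max(r,\delta/C)$. These give the remaining assertions.
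\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:continua}]
Suppose that the statement fails for some $\epsilon$. Then there is a \emph{bad sequence}: a sequence of chains and numbers $N\to\infty$ with $n\le N$, with errors at most $\gamma r_{j+1}$ where $\gamma\to0$, and with $b_0\le o(N)$ and $b_n\ge\epsilon N$. We suppress the index of the sequence and pass to subsequences freely. We call a quantity \emph{large} if its ratio to $N$ is bounded below by a positive constant.

Put $\delta_j=\sigma(x_j,\Crit)$, $\hat\delta_j=\max(r_j,\delta_j)$ and $B_j(y)=B(x_j,r_je^y)$. The radius of $p(X_j)$ differs from $r_{j+1}$ by at most $2\gamma r_{j+1}$. So Lemma \ref{lem:dist} gives $b_j-C\le b_{j+1}\le db_j+C$, and for $y\ge0$
\begin{equation}\label{eq:step}
p\bigl(B_j(y)\bigr)\subset B_{j+1}\Bigl(y+(d-1)\log\bigl(1+C_1r_je^y/\hat\delta_j\bigr)+3\gamma\Bigr).
\end{equation}

By a diagonal argument we choose the bad sequence so that $\lim n/N$ is as small as possible. Discarding the chain up to and including the last index with $b_j<\sqrt N$, we may assume that $b_j\ge\sqrt N$ for all $j$. Minimality has the following consequence:
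\begin{equation}\label{eq:minimal}
\text{if $b_i$ is large, then $\min\nolimits_{k\ge i}b_k$ is large.}
\end{equation}
Indeed, if $b_k=o(N)$ along a subsequence, then $k-i\ge(b_i-b_k)/C$ is large. The chains $X_k,\dots,X_n$ then form a bad sequence with a smaller limit.

\medskip
\noindent\emph{Claim. If $b_{n'}$ is large, then there is $i<n'$ such that $b_i$ is large and $\delta_i\le r_ie^{o(N)}$.}
\medskip

Let $\eta=N^{-1/8}$. An index $j<n'$ is a \emph{passage at $c\in\Crit$} if $\sigma(x_j,c)<\eta$. By Lemma \ref{lem:sparse} there are $o(N)$ passages. Put $\rho_j=3\hat\delta_j$ at passages and $\rho_j=\eta^2$ for all other $j\le n'$, and let $\beta_j=\log(\rho_j/r_j)\ge0$. Put $e_j=C$ at passages and $e_j=C(\eta+\gamma)$ otherwise. For a suitable $C$, \eqref{eq:step} gives
\begin{align}
p(B_j(y))&\subset B_{j+1}(y+e_j) &&\text{for }0\le y\le\beta_j,\label{eq:lin}\\
p(B_j(\beta_j+h))&\subset B_{j+1}(\beta_j+dh+e_j) &&\text{for }h\ge0,\text{ at passages}.\label{eq:nonlin}
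\end{align}
The sums $\Sigma_j=e_0+\dots+e_{j-1}$ are $o(N)$. Define
$$
\mu_j=\min_{j\le k\le n'}(\beta_k-\Sigma_k),\qquad \ell_j=\mu_{j+1}-\mu_j\ge0 .
$$
Since $\mu_0\le b_0$ and $\mu_{n'}=b_{n'}-o(N)$, the sum of the \emph{losses} $\ell_j$ is large. By \eqref{eq:lin}, if $\mu\le\mu_i$ and $\mu+\Sigma_i\ge0$, then
\begin{equation}\label{eq:nest}
p^{k-i}\bigl(B_i(\mu+\Sigma_i)\bigr)\subset B_k(\mu+\Sigma_k)\qquad\text{for }i\le k\le n'.
\end{equation}
Call $j$ a \emph{record} if $\ell_j>0$. At a record we have $\mu_j=\beta_j-\Sigma_j$, so by Lemma \ref{lem:dist}
\begin{equation}\label{eq:loss}
\ell_j\le\beta_{j+1}-\beta_j\le d\log(1/\rho_j)+C.
\end{equation}

Consider first the records that are not passages. Partition the sphere into $O(\sqrt N)$ cells of diameter at most $\eta^2/4$. Let $i<k$ be two such records with $x_i$ and $x_k$ in the same cell. By \eqref{eq:nest}, $p^{k-i}$ maps $B(x_i,\eta^2)$ into $B(x_k,\eta^2e^{\mu_i-\mu_k})$. So \eqref{eq:trap} gives $\mu_k-\mu_i\le\log4$. Using \eqref{eq:loss} for the last record in the cell, we see that each cell contributes a loss of $O(\log N)$. The total loss at these records is $o(N)$.

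Now let $i<k$ be consecutive records among the passages at $c$, and put $s=\rho_ie^{\ell_i/d}$. By \eqref{eq:nonlin}, $p$ maps $B(x_i,s)$ into $B_{i+1}(\mu_{i+1}+\Sigma_{i+1})$. By \eqref{eq:nest},
$$
p^{k-i}\bigl(B(c,2s/3)\bigr)\subset p^{k-i}\bigl(B(x_i,s)\bigr)\subset B(x_k,\rho_k)\subset B(c,2\rho_k).
$$
Applying \eqref{eq:trap} to $B(c,4\rho_k)$ we get $s<6\rho_k$, that is, $\ell_i<d\log(6\rho_k/\rho_i)$. These estimates telescope. With \eqref{eq:loss} for the last record, the total loss at the passages at $c$ is at most
$$
d\log(1/\rho_{i(c)})+o(N),
$$
where $i(c)$ is the first record among them.

We may assume that each $\log(1/\rho_{i(c)})$ is either large or $o(N)$. At least one is large, since the total loss is large. Let $i$ be the smallest $i(c)$ for which it is large. The total loss before $i$ is $o(N)$, so $\beta_i=\mu_i+\Sigma_i=o(N)$. Thus $\delta_i\le\rho_i=r_ie^{o(N)}$, and $b_i\ge\log(1/\rho_i)$ is large. This proves the claim.

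\medskip

Apply the claim with $n'=n$ to obtain $i_1$. Given $i_h$, apply it to the first $n'$ with $b_{n'}\ge b_{i_h}/2$. This gives $i_{h+1}<i_h$ with $b_{i_{h+1}}<b_{i_h}/2$. After $2d-1$ steps we have two indices $i<k$ and a single critical point $c$ such that $b_i$ is large and
$$
r_k\le r_i^2,\qquad \sigma(x_i,c)\le r_ie^{o(N)},\qquad \sigma(x_k,c)\le r_ke^{o(N)}.
$$
Put $\rho=\max(r_i,\sigma(x_i,c))$. Then $B(c,\rho)\subset B_i(y)$ with $0\le y=o(N)$. We follow this ball up to time $k$ using \eqref{eq:step}.

By \eqref{eq:minimal} there is a fixed $\tau>0$ with $r_j\le e^{-\tau N}$ for all $j\ge i$. By Lemma \ref{lem:sparse}, only a bounded number of these $j$ satisfy $\delta_j\le e^{-\tau N/2}$. At such a step $y$ is replaced by at most $dy+C$. At every other step $y$ increases by $o(1)$, uniformly, as long as $y\le\tau N/4$. Hence $y$ remains $o(N)$, and
$$
p^{k-i}\bigl(B(c,\rho)\bigr)\subset B\bigl(c,r_ke^{o(N)}\bigr)\subset B(c,\rho/2).
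$$
This contradicts \eqref{eq:trap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continua}]
We may assume that $\epsilon\le a/(3d)$. Let $\gamma'\le\min(\epsilon,\gamma(\epsilon))$ be small, and suppose that $n$ is the first index with $r_n<e^{-\epsilon n}$. For $m\le j<n$, Lemma \ref{lem:dist} gives
$$
r_{j+1}\ge e^{-aj/3}/C_1-2e^{-aj}\ge e^{-aj/2}.
$$
So the $j$-th error is at most $e^{-am/2}r_{j+1}\le\gamma(\epsilon)r_{j+1}$. Proposition \ref{prop:continua} with $N=n$ gives a contradiction.
\end{proof}

\section{Fatou disks}\label{sec:disks}

Call a non-constant holomorphic map $\zeta\colon\D_{16}\to\Ch$ \emph{small} if its image has diameter at most $1/(4L)$. Its \emph{radius} is the radius of $\zeta(\overline\D)$ about $\zeta(0)$. For $2\le t\le4$ let $U_\zeta(t)$ be the smallest simply connected domain, in the chart at $\zeta(0)$, that contains $\zeta(\D_t)$.

\begin{lemma}\label{lem:fill}
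There is an absolute constant $c_1\in(0,1)$ such that the following holds for every small map $\zeta$ of radius $r$, and for $t,t'\in[2,4]$.
\begin{enumerate}[(i)]
\item If $t<t'$, then $U_\zeta(t')$ contains the closed $c_1(t'-t)^2r$-neighborhood of $U_\zeta(t)$.
\item $U_\zeta(4)\subset B(\zeta(0),\sqrt{2r})$.
\item If $\tilde\zeta$ is small and $f_w(\zeta(\D_t))\subset U_{\tilde\zeta}(t')$, then $f_w(U_\zeta(t))\subset U_{\tilde\zeta}(t')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the chart at $\zeta(0)$. Let $\phi\colon\D\to U_\zeta(t')$ be a Riemann map with $\phi(0)=0$. By the Schwarz lemma, $U_\zeta(t)\subset\phi(\D_{t/t'})$ and $\zeta(\overline\D)\subset\phi(\overline{\D}_{1/2})$. By Koebe's theorems $r\le2|\phi'(0)|$, and the distance from $\phi(v)$ to $\partial U_\zeta(t')$ is at least $(1-|v|)^2|\phi'(0)|/16$. This proves (i). Statement (ii) follows from the three circles theorem for the radii $1,4,16$.

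For (iii), note that $f_w$ has no poles on $B(\zeta(0),1/(4L))$ when the target is given the chart at $\tilde\zeta(0)$. By the argument principle, the components of $f_w^{-1}(U_{\tilde\zeta}(t'))$ in the interior of this ball are simply connected. One of them contains $\zeta(\D_t)$, and hence $U_\zeta(t)$.
\end{proof}

\begin{lemma}\label{lem:trapping}
Let $\zeta_j$ be small maps of radius $r_j$ with $\sigma(p\circ\zeta_j,\zeta_{j+1})\le\epsilon_j$, where $\epsilon_j>0$. Suppose that $\sum\sqrt{\epsilon_j/r_{j+1}}<\infty$. Then for large $j$ there are domains $U_j\ni\zeta_j(0)$ of diameter at most $1/2$, such that $U_{j+1}$ contains the closed $\epsilon_j$-neighborhood of $p(U_j)$.
\end{lemma}

\begin{proof}
Put $h_j=\sqrt{\epsilon_j/(c_1r_{j+1})}$. Starting at a large index with $t_j=2$, define $t_{j+1}=t_j+2h_j$, so that $t_j\le4$ for all $j$. Let $U_j=U_{\zeta_j}(t_j)$. By Lemma \ref{lem:fill}(i), the domain $U_{\zeta_{j+1}}(t_j+h_j)$ contains $p(\zeta_j(\D_{t_j}))$. By (iii) it contains $p(U_j)$. Now apply (i) again.
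\end{proof}

Let $(z,w)$, with $w\in\D$, lie in a Fatou disk. Parametrize a disk around $z$ by $\D_{16}$, with center $z$, and let $\zeta_j$ be the first coordinate of $F^j$ on it. By equicontinuity all $\zeta_j$ are small if the disk is small enough.

Suppose that Lemma \ref{lem:trapping} applies, with numbers $\epsilon_j\ge\sup_{\D}|g^j|$. Then the domains $V_j=U_j\times g^j(\D)$ satisfy $F(V_j)\subset V_{j+1}$. By Montel's theorem they lie in the Fatou set. They meet the invariant fiber, and $F^j(z,w)\in V_j$. We conclude:
\begin{equation}\label{eq:criterion}
\text{if }\ \sum\sqrt{\epsilon_j/r_{j+1}}<\infty,\ \text{ then $(z,w)$ is not stray.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:shrink}]
The sets $\zeta_j(\overline\D)$, with base points $\zeta_j(0)$, form a chain with errors at most $\epsilon_j=e^{-2aj}$. Suppose that $r_m\ge e^{-\gamma_0m}$ for some $m\ge1/\gamma_0$. Then Corollary \ref{cor:continua} gives $r_j\ge e^{-aj}$ for all $j\ge m$, which contradicts \eqref{eq:criterion}. If $w=0$ the errors vanish, and Proposition \ref{prop:continua} with $N=j$ gives the same lower bound for large $j$.
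\end{proof}

\section{The super-attracting case}\label{sec:super}

When the errors decay doubly exponentially, the following crude bound can take the place of Proposition \ref{prop:continua}.

\begin{lemma}\label{lem:growth}
For every $M\ge2$ there is $\eta>0$ with the following property. Let $z_m,\dots,z_n$ have distance at least $\eta_0$ from $\Att$ and satisfy $\sigma(p(z_j),z_{j+1})\le\eta$. Let $M'\ge1$ and $b_m,\dots,b_n\ge0$. Suppose that $b_{j+1}\le M(b_j+1)$ for all $j$, and that $b_{j+1}\le b_j+M'$ whenever $\sigma(z_j,\Crit)>\eta$. Then
$$
b_n\le(2M)^{2d}(3/2)^{n-m}(b_m+5M').
$$
\end{lemma}

\begin{proof}
The quantity $b_j+5M'$ grows by a factor of at most $2M$ when $\sigma(z_j,\Crit)\le\eta$, and by at most $6/5$ otherwise. By Lemma \ref{lem:sparse} the first case occurs at most $2d(1+(n-m)/Q)$ times, where $Q=c_0\log(1/\eta)$. Choose $\eta$ so small that $(2M)^{2d/Q}\le5/4$.
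\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} when $g'(0)=0$]
For polynomial fiber maps this is due to Lilov \cite{Lilov}. After rescaling we have $|g(w)|\le|w|^2/e$ on $\D$, so we can take $\epsilon_j=e^{1-2^j}$. Suppose that there is a stray point, and define $\zeta_j$ and $r_j$ as above. By Lemma \ref{lem:dist}, the numbers $b_j=\log(1/r_j)$ satisfy the hypotheses of Lemma \ref{lem:growth} from some index on. Hence $b_j=O((3/2)^j)$, which contradicts \eqref{eq:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinity}]
Identify the line at infinity with $\Ch$, let $p$ be the restriction of $G$ to it, and let $\pi$ be the projection onto it from the origin. For large $Z$ we have $\|G(Z)\|\asymp\|Z\|^d$ and $\sigma(\pi(G(Z)),p(\pi(Z)))=O(1/\|Z\|)$. Put $R_j=Ce^{d^j}$ with $C$ large. Then $\|Z\|>R_j$ implies
$$
\|G(Z)\|>R_{j+1}\quad\text{and}\quad\sigma\bigl(\pi(G(Z)),p(\pi(Z))\bigr)\le\epsilon_j:=e^{-d^j}.
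$$
Consider a small disk in $\{\|Z\|>R_0\}$ on which the maps $\zeta_j=\pi\circ G^j$ are small. If Lemma \ref{lem:trapping} applies to them, then $G$ maps $V_j=\{\|Z\|>R_j,\ \pi(Z)\in U_j\}$ into $V_{j+1}$, where points at infinity are included. So the center of the disk is eventually mapped into a Fatou component that meets the line at infinity. The same conclusion holds if the center converges to an attracting cycle of $p$. Otherwise $\zeta_j(0)$ has distance more than $3\eta_0$ from $\Att$ for large $j$, and we assume this from now on.

As long as $b_j\le d^j/(4d)$ and $j$ is large, the error $\epsilon_j$ is negligible compared to $r_j^d$. Lemma \ref{lem:dist} then gives the inequalities required in Lemma \ref{lem:growth}. By induction, there is $\alpha>0$ such that $b_m\le\alpha d^m$ for a single large $m$ implies $b_j\le d^j/(4d)$ for all $j\ge m$. In that case Lemma \ref{lem:trapping} applies. Here $\alpha$ and the threshold for $m$ depend at most on the center of the disk. For a Fatou disk inside the line at infinity there are no errors, so $b_j=O((3/2)^j)$. Thus the Fatou set of $p$ lies in that of $G$. By Sullivan's theorem, the Fatou components that meet the line at infinity are preperiodic.

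Suppose now that some wandering component contains a point with unbounded orbit. Passing to an iterate, it contains a small ball $P\subset\C^2$ on which $\|Z\|>R_0$. We apply the above to all linear disks through the center of $P$. After shrinking $P$, we find that $\pi(G^j(P))$ has radius at most $e^{-\alpha d^j}$ for all large $j$. Define
$$
t_j(Z)=-\log\frac{|\det DG^j(Z)|}{\|G^j(Z)\|^2}.
$$
After a unitary change of the target coordinates we have $G^j=(x,y)$ on $P$, with $|x/y|\le2e^{-\alpha d^j}$ and $\log|y|=O(d^j)$. Since $dx\wedge dy=y^2\,d(x/y)\wedge d\log y$, Cauchy's estimates give
\begin{equation}\label{eq:jac}
t_j\ge\alpha d^j/2
\end{equation}
for large $j$, on a smaller ball $P'$.

We claim that there is $M$ such that, for almost every $Z\in P'$, we have $t_{j+1}\le M(t_j+1)$ for all large $j$. For an integer $k\ge\alpha d^j/2$, let $P_{j,k}\subset P'$ be the set where $t_j\le k$ and $t_{j+1}>Mk$. On this set $|\det DG^j|\ge e^{-k}$. Its image under $G^j$ lies in
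$$
\bigl\{Z:\ \|Z\|\le e^{Ck},\ |\det DG(Z)|\le e^{(C-M)k}\bigr\},
$$
with $C$ independent of $M$. After a linear change of coordinates, $\det DG$ is a constant multiple of a monic polynomial of degree $2d-2$ in the first variable. So the displayed set has volume at most $e^{-4k}$ if $M$ is large. The map $G^j$ has degree $d^{2j}\le e^k$, and the change of variables formula shows that $P_{j,k}$ has volume at most $e^{-k}$. The claim follows from the Borel--Cantelli lemma.

The leading homogeneous part of $\det DG$ vanishes only in the directions given by $\Crit$. Hence $t_{j+1}-t_j$ is bounded above when $\pi(G^j(Z))$ has distance more than $\eta$ from $\Crit$ and $j$ is large. Lemma \ref{lem:growth} now gives $t_j=O((3/2)^j)$ almost everywhere on $P'$, which contradicts \eqref{eq:jac}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
By Theorem \ref{thm:infinity} all orbits in a wandering component are bounded. The component therefore lies over a bounded Fatou component of $g$. By Theorem \ref{thm:main}, applied to an iterate of $F$, the latter is not part of an attracting basin. Sullivan's theorem and the classification of periodic components finish the proof.
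\end{proof}

\section{Propagation of smallness}\label{sec:small}

We state the two lemmas of this section for two variables. They apply to one variable by adding a dummy variable.

We use Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Levin}. It says that if $\phi$ is holomorphic on $\overline\D_{2e\rho}$, with $\phi(0)=1$ and maximum modulus $M$, and if $0<h<1$, then
$$
\log|\phi|\ge-\bigl(2+\log(3e/2h)\bigr)\log M
$$
on $\overline\D_\rho$, outside disks whose radii add up to at most $4h\rho$.

\begin{lemma}\label{lem:remez}
Let $R$ be sufficiently large, let $H$ be holomorphic on $\D_{R^2}^2$ with $|H|\le1$, and let $S\subset\D^2$ have volume at least $1/R$. Then $|H|\le(\sup_S|H|)^{1/8}$ on $\D_R^2$.
\end{lemma}

\begin{proof}
Assume that $H\not\equiv0$. The function $\mu(r)=\log\sup_{\D_r^2}|H|$ is non-positive and convex in $\log r$. Hence
$$
\mu(18)-\mu(1)\le\frac{3|\mu(1)|}{2\log R}\qquad\text{and}\qquad\mu(R)\le\frac{\mu(1)}2 .
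$$
Choose a point of $\overline\D^2$ where $\log|H|=\mu(1)$. Apply Cartan's theorem on every complex line through this point, with $\rho=3$ and $h=1/R$. Integrating over the lines, we obtain
$$
\log|H|\ge\mu(1)-2\log R\,\bigl(\mu(18)-\mu(1)\bigr)\ge4\mu(1)
$$
on $\D^2$, outside a set of volume $O(R^{-2})$. This set cannot contain $S$. Therefore $\log\sup_S|H|\ge4\mu(1)\ge8\mu(R)$.
\end{proof}

Let $h\colon\D_{R^2}^2\to\Ch$ be holomorphic, with image of diameter at most $1/2$. Applying the lemma in the chart at a point of $h(S)$ gives
\begin{equation}\label{eq:remez}
\diam h(\D_R^2)\le3\bigl(\diam h(S)\bigr)^{1/8}.
\end{equation}
For iterates, the required bound on the large polydisk can be obtained inductively.

\begin{lemma}\label{lem:prop}
For every $T$ there is $\theta\in(0,1/2)$ such that the following holds for large $\Lambda$. Let $h_0,\dots,h_q$, with $q\le T\Lambda$, be holomorphic maps from $\D^2_{e^\Lambda}$ to $\Ch$. Suppose that
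\begin{enumerate}[(a)]
\item the image of $h_0$ has diameter at most $e^{-\Lambda}$, and $\sigma(h_{j+1},\phi_j\circ h_j)\le e^{-\Lambda}$ for some $L$-Lipschitz maps $\phi_j$;
\item there is a set $S\subset\D^2$ of volume at least $e^{-\theta\Lambda}$ with $\diam h_j(S)\le e^{-\Lambda}$ for all $j$.
\end{enumerate}
Then, with $R=e^{\theta\Lambda}$, we have $\diam h_j(\D^2_{R^2})\le1/2$ for all $j$.
\end{lemma}

\begin{proof}
Put $k=\lfloor\Lambda/(10\log L)\rfloor$ and $R_i=\exp(2^{-i}\Lambda)$. Let $I=\lceil20T\log L\rceil$, so that $q\le Ik$, and let $\theta=2^{-I-2}$. Suppose that $i\le I$ and
$$
\diam h_{ik}(\D^2_{R_i})\le3e^{-\Lambda/8},
$$
as is the case for $i=0$. For $ik\le j\le\min(q,(i+1)k)$, hypothesis (a) gives
$$
\diam h_j(\D^2_{R_i})\le L^k\bigl(3e^{-\Lambda/8}+2e^{-\Lambda}\bigr)\le5e^{-\Lambda/40}\le1/2.
$$
Since $R_i=R_{i+1}^2$ and $R_{i+1}\ge R$, hypothesis (b) and \eqref{eq:remez} give the inductive assumption for $i+1$. The lemma follows because $R_i\ge R^2$.
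\end{proof}

\section{Forcing returns to the critical points}\label{sec:returns}

In this section we prove Proposition \ref{prop:returns}. Fix a stray point $(z,w)$ with $w\in\D$, and define $\zeta_j$ and $r_j=e^{-b_j}$ as in Section \ref{sec:disks}. Write $z_j=\zeta_j(0)$, and from now on abbreviate $f_{\lambda^jw}$ to $f_j$. Put $F_{i,j}=f_{j-1}\circ\dots\circ f_i$, and let $\delta_j$ be the distance from $z_j$ to the critical set of $f_j$.

All indices below are large. By Proposition \ref{prop:shrink} and Lemma \ref{lem:dist},
\begin{equation}\label{eq:b}
b_j\ge\gamma_0j,\qquad b_{j+1}\le2db_j,\qquad b_j\ge b_i/C_0\ \text{ for }j\ge i,
\end{equation}
where $C_0=1+(\log L)/\gamma_0$. The last inequality holds because $b_i\le b_j+j\log L$.

\begin{lemma}\label{lem:pull}
Let $0<\vartheta\le1/2$, let $k$ be sufficiently large, and let $l>k$ satisfy $b_l\ge2b_k/\vartheta$. Then there are $m$ with $k\le m<l$ and $s\ge\max(r_m,3\delta_m)$ such that
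$$
F_{m,j}\bigl(B(z_m,s)\bigr)\subset B(z_j,e^{-\gamma_1j})\ \text{ for }m\le j\le l,
\qquad
F_{m,l}\bigl(B(z_m,s)\bigr)\subset B(z_l,r_l^{1-\vartheta}).
$$
In particular $\delta_m\le e^{-\gamma_1m}$.
\end{lemma}

\begin{proof}
Put $s_l=r_l^{1-\vartheta}\le e^{-\gamma_0l/2}$. Going backwards, let $s_j$ be the largest radius not exceeding $e^{-\gamma_1j}$ for which $f_j(B(z_j,s_j))\subset B(z_{j+1},s_{j+1})$. Put $y_j=\log(s_j/r_j)$, so that $y_l=\vartheta b_l$.

Call $j$ \emph{ordinary} if $s_j<\min(3\delta_j,e^{-\gamma_1j})$. In that case $f_j(B(z_j,s_j))$ reaches the boundary of $B(z_{j+1},s_{j+1})$. Lemma \ref{lem:dist}, applied with the radius $\max(s_j,r_j)$, then gives
$$
y_{j+1}\le\max(y_j,0)+e_j,\qquad e_j=(d-1)\log\bigl(1+C_1\min(3,e^{-\gamma_1j}/\delta_j)\bigr).
$$
By Lemma \ref{lem:sparse}, the indices with $\delta_j\le e^{-\gamma_1j/2}$ have density zero. Hence $\sum_{j<l}e_j=o(l)$, which is at most $\vartheta b_l/4$. So if all $j$ with $i\le j<l$ are ordinary, then $y_i\ge3\vartheta b_l/4$.

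On the other hand $y_k<b_k\le\vartheta b_l/2$. Thus there is a last index $m\in[k,l)$ that is not ordinary, and $y_{m+1}\ge3\vartheta b_l/4$. By Lemma \ref{lem:dist}, $f_m$ maps $B(z_m,r_m)$ into $B(z_{m+1},Cr_{m+1})$, so $s_m\ge r_m$.

If $s_m=e^{-\gamma_1m}$, then Corollary \ref{cor:continua} for the chain $F_{m,j}(B(z_m,s_m))$ gives $s_l\ge e^{-\gamma_0l/4}$, which is false. Therefore $s_m\ge3\delta_m$, and we take $s=s_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:returns}]
Put $K_1=160K_0C_0$ and $T=24dK_1C_0/\gamma_0$. Let $\theta$ be given by Lemma \ref{lem:prop}, put $\vartheta=\theta/(6C_0)$, and fix an integer $K_2\ge64d^2K_1/\vartheta$. None of these constants depends on the stray point.

\medskip
\noindent\emph{Choice of the times.}
There are arbitrarily large $k$ with $b_{K_2k}\ge K_2b_k/2$. Otherwise $b_j/j$ would tend to zero along a geometric progression. Fix such a $k$, and let $l<k'<l'$ be the first indices after $k$ with, respectively,
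$$
b_l\ge2b_k/\vartheta,\qquad b_{k'}\ge K_1b_l,\qquad b_{l'}\ge4b_{k'}.
$$
By \eqref{eq:b} we have $b_l\le4db_k/\vartheta$ and $b_{k'}\le2dK_1b_l$. So $4b_{k'}\le K_2b_k/2$, and $l'\le K_2k$.

Lemma \ref{lem:pull} for $(k,l)$ provides $m$ and $s$. The same lemma for $(k',l')$, with $1/2$ in place of $\vartheta$, provides an index $n\in[k',l')$ with $\delta_n\le e^{-\gamma_1n}$. We have $m<l<n\le K_2m$, and by \eqref{eq:b}
\begin{equation}\label{eq:bn}
b_m\le b_l,\qquad160K_0b_l\le b_n\le8dK_1b_l.
\end{equation}

\medskip
\noindent\emph{From time $l$ to time $n$.}
By Lemma \ref{lem:fill}, for $j\ge l$,
$$
F_{l,j}\bigl(B(z_l,c_1r_l)\bigr)\subset F_{l,j}\bigl(U_{\zeta_l}(4)\bigr)\subset U_{\zeta_j}(4)\subset B\bigl(z_j,\sqrt{2r_j}\bigr).
$$
Using the chart at $z_l$, consider the maps $\xi\mapsto F_{l,j}(c_1r_l\xi)$ for $l\le j\le n$. Put $\Lambda=b_l/(3C_0)$. By \eqref{eq:b} and \eqref{eq:bn} we have $n\le b_n/\gamma_0\le T\Lambda$ and $2\sqrt{2r_j}\le e^{-\Lambda}$. So Lemma \ref{lem:prop} applies, with $S$ the unit disk. By \eqref{eq:remez}, the images of $\{|\xi|<e^{\theta\Lambda}\}$ have diameter at most $3(2\sqrt{2r_j})^{1/8}\le r_j^{1/20}$. This disk covers $B(z_l,r_l^{1-\vartheta})$, because $r_l^{-\vartheta}=e^{\theta\Lambda/2}$. Combining this with Lemma \ref{lem:pull}, we obtain
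\begin{equation}\label{eq:ball}
F_{m,j}\bigl(B(z_m,s)\bigr)\subset B(z_j,e^{-\gamma_1j})\ \text{ for }m\le j\le n,
\qquad
\diam F_{m,n}\bigl(B(z_m,s)\bigr)\le e^{-b_n/20}.
\end{equation}

\medskip
\noindent\emph{The ball around the critical point.}
Let $c$ be a critical branch with $\sigma(z_m,c(\lambda^mw))=\delta_m$, and let $u=\lceil\log(3/2s)\rceil$. Then $W_m\subset B(z_m,s)$ and $u\le b_m+2\le2b_l$. By \eqref{eq:bn} and \eqref{eq:ball}, $\diam W_n\le e^{-4K_0u}$, and
\begin{equation}\label{eq:W}
W_j\subset B(z_j,2e^{-\gamma_1j})\ \text{ for }m\le j\le n,
\qquad
\diam W_n\le\min\{e^{-2K_0u},e^{-\gamma_0n/20}\}.
\end{equation}

If $u$ exceeds $u_*=\lceil4n\log L\rceil$, we replace it by $u_*$, and we check that \eqref{eq:W} still holds. By the Lipschitz bound the new sets $W_j$ have diameter at most $e^{-n}$, so only the bound $e^{-2K_0u_*}$ needs an argument. The concentric ball of radius $L^{-n}/4$ is mapped by $F_{m,n}$ to a set of diameter at most $1/2$. The three circles theorem for the radii $e^{-u}<e^{-u_*}<L^{-n}/4$ shows that the new $W_n$ has diameter at most
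$$
C\exp\Bigl(-4K_0u\cdot\frac{2u_*}{3u}\Bigr)\le e^{-2K_0u_*}.
$$

We now have $n,u\le Cm$, with $C$ independent of the stray point. Recall that $\sigma(z_j,\Att)>3\eta_0$, and note that $\sigma(z_n,\Crit)\le2e^{-\gamma_1n}$. So \eqref{eq:W} implies (R1), (R2) and (R3), each with a margin of at least $e^{-Cm}$. Moving $w$ by at most $e^{-Km}$ moves each $W_j$ by at most $2L^ne^{-Km}$ in the Hausdorff distance. For a sufficiently large constant $K$ the three conditions therefore persist. Since $m\ge k$ and $k$ was arbitrarily large, the proposition follows.
\end{proof}

\section{Areas of the excluded sets}\label{sec:area}

It remains to prove Proposition \ref{prop:area}. Let $m$ be large, let $n\le Km$, and suppose that $Y=Y(m,n,c,u)$ is not empty. Condition (R1) gives $e^{-u}\le e^{-\gamma_1m/2}$. Put
$$
\gamma_2=\min\{\gamma'(\gamma_1/(40K)),\ \gamma_1/10\},\qquad\Lambda=\gamma_2m/2.
$$
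Let $\theta$ be given by Lemma \ref{lem:prop} for $T=2K/\gamma_2$, and put $R=e^{\theta\Lambda}$. We will show that $Y$ has area at most $C/R$, which proves the proposition.

For $m\le j\le n$ and $|\xi|,|w|\le3e^\Lambda$ define
$$
h_j(\xi,w)=f_{\lambda^{j-1}w}\circ\dots\circ f_{\lambda^mw}\bigl(c(\lambda^mw)+e^{-u}\xi\bigr),\qquad v_j(w)=h_j(0,w),
$$
where the sum is taken in the chart at $c(0)$. On this polydisk $|\lambda^jw|\le e^{-aj}$, and the image of $h_m$ has diameter at most $e^{-\Lambda}$. So hypothesis (a) of Lemma \ref{lem:prop} holds, with $\phi_j=p$.

For $w_0\in Y$, let $D(w_0)$ be the largest closed disk centered at $w_0$, of radius at most $2$, such that
$$
v_j\bigl(D(w_0)\bigr)\subset B\bigl(v_j(w_0),e^{-\gamma_2m}\bigr)\qquad\text{for }m\le j\le n.
$$

\subsection{The critical orbit depends weakly on the fiber}

Suppose that some $D(w_0)$ has radius $2$, so that it contains $\D$. Assume, for a contradiction, that $Y$ has area at least $1/R$. Put $S=\D\times Y$. By (R1),
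$$
\diam h_j(S)\le2e^{-\gamma_2m}+2e^{-\gamma_1m/2}\le e^{-\Lambda}.
$$
By Lemma \ref{lem:prop}, the set $h_n(\D^2_{R^2})$ has diameter at most $1/2$. In the chart at $v_n(w_0)$, the function
$$
H(\xi,w)=\tfrac12\bigl(h_n(\xi,w)-h_n(0,w)\bigr)
$$
is therefore holomorphic and bounded by $1$ on $\D^2_{R^2}$. By (R2) we have $|H|\le e^{-N'}$ on $S$, where $N'=\max(K_0u,\gamma_0n/100)$. Lemma \ref{lem:remez} gives $|H|\le e^{-N'/8}$ on $\D_R^2$.

Now put $w=0$. The continua $X_j=p^j(B(c(0),e^{-u}))$, for $0\le j\le n-m$, have base points $v_{m+j}(0)$. These are within $e^{-\gamma_2m}$ of $v_{m+j}(w_0)$, so by (R1) they have distance at least $\eta_0$ from $\Att$. We thus have a chain without errors, whose last radius is at most $2e^{-N'/8}$. Take $N=100N'/\gamma_0$. Then $N\ge n$ and $u\le N/K_0$. By the choice of $K_0$, Proposition \ref{prop:continua} shows that the last radius is at least
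$$
e^{-\gamma_0N/1000}=e^{-N'/10}.
$$
This is a contradiction for large $m$. So in this case $Y$ has area less than $1/R$.

\subsection{The critical orbit depends strongly on the fiber}

Suppose now that every $D(w_0)$ has radius less than $2$. Fix one such disk $D$, with center $w_0$ and radius $\rho$. By maximality, there is an index $j$ for which $v_j(D)$ has radius exactly $e^{-\gamma_2m}\ge e^{-\gamma_2j}$ about $v_j(w_0)$. We apply Corollary \ref{cor:continua} to the chain $v_j(D),\dots,v_n(D)$ and obtain
\begin{equation}\label{eq:spread}
\diam v_n(D)\ge e^{-\gamma_1n/(40K)}\ge e^{-\gamma_1m/40}.
\end{equation}

Lemma \ref{lem:prop} applies to the maps $\tau\mapsto v_j(w_0+\rho\tau)$, with $S$ the unit disk. So \eqref{eq:remez} can be used for the last of these maps. Let $c'\in\Crit$, and suppose that $v_n$ takes values in $B(c',e^{-\gamma_1m/2})$ on a subset of $D$ of area at least $\rho^2/R$. Then \eqref{eq:remez} gives
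$$
\diam v_n(D)\le3\bigl(2e^{-\gamma_1m/2}\bigr)^{1/8},
$$
which contradicts \eqref{eq:spread}. By (R3) it follows that $Y\cap D$ has area at most $2d\rho^2/R$.

By the Besicovitch covering theorem, $Y$ is covered by a subfamily of the disks $D(w_0)$ with bounded overlap. These disks lie in $\D_3$, so $Y$ has area at most $C/R$. This completes the proof of Proposition \ref{prop:area}, and with it the proofs of Proposition \ref{prop:main} and Theorem \ref{thm:main}. \hfill$\square$

\end{document}
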